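\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3.3cm,right=3.3cm,top=3.3cm,bottom=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\renewcommand{\S}{\mathcal{S}}
\newcommand{\de}{\partial}
\newcommand{\La}{\Lambda}
\newcommand{\av}[1]{\langle #1 \rangle}
\newcommand{\dav}[1]{\langle\!\langle #1 \rangle\!\rangle}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\bkt}{\beta_{\mathrm{KT}}}
\newcommand{\JR}{J_{\mathrm{R}}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\step}[2]{\medskip\noindent\underline{Step #1} (#2)}

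\title[The $N$-clock model at positive temperature]{The $N$-clock model at positive temperature:\\ Sharp thresholds for the massless phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the ferromagnetic $N$-clock model on the square lattice at positive temperature. Fr\"ohlich and Spencer proved that, for large $N$, it has a massless phase like the $XY$ model. We determine both ends of this phase as $N\to+\infty$. The inverse temperature at which exponential decay is lost converges to the Berezinskii--Kosterlitz--Thouless point of the $XY$ model. The inverse temperature at which magnetization appears is asymptotic to $\JR N^2/4\pi^2$, where $\JR$ is the roughening point of the discrete Gaussian model. For every even $N\geq4$ we prove a correlation inequality of Lieb type and deduce that the transitions are sharp and critical: the susceptibility diverges at the first threshold, the interface tension vanishes continuously at the second, and truncated spin correlations decay exponentially outside the interval between them.
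\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The planar $XY$ model never magnetizes, but at low temperature it has a massless phase in which vortices are bound and correlations decay slowly~\cite{Ber,KT,FS}. In the $N$-clock model the spins are restricted to $N$ equally spaced directions, and the system orders at low temperature. It has been predicted since~\cite{JKKN,EPS} that for $N\geq5$ the massless phase of the $XY$ model survives between the disordered and the ordered phase. Fr\"ohlich and Spencer~\cite{FS} proved this for large $N$. Their expansion requires a dilute gas of defects, and so it reaches neither end of the massless phase.

The question of when the $N$-clock model behaves like the $XY$ model was taken up from a variational viewpoint by Cicalese, Orlando, and Ruf~\cite{COR,COR2,COR3}. They found that low-energy states are governed by vortices or by interfaces, according to how fast $N$ diverges with respect to the lattice spacing. Here we study the same question for the Gibbs measures, at all temperatures. We begin by describing the setting.

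Let $N\geq3$, $\theta_N:=2\pi/N$, and $\S_N:=\theta_N\ZZ/2\pi\ZZ$. The $XY$ model corresponds to $\S_\infty:=\RR/2\pi\ZZ$. Spins are written as $u_x=\exp(\iota\varphi_x)$, where $\iota$ is the imaginary unit and $\varphi_x\in\S_N$. At inverse temperature $\beta$ a spin field on a finite set $\La\subset\ZZ^2$ has probability proportional to
\begin{equation}\label{eq:gibbs}
\exp\Big(\beta\sum_{xy}\cos(\varphi_x-\varphi_y)\Big)\,,
\end{equation}
where the sum runs over nearest neighbor edges. This is the Gibbs weight of the energy in~\cite{COR}, with unit lattice spacing. We write $\av{\cdot}^{\mathrm f}_\La$ for the expectation with free boundary conditions and $\av{\cdot}^0_\La$ for the one with $\varphi=0$ outside $\La$. With $|x|:=\max\{|x_1|,|x_2|\}$ and $\La_n:=\{x\in\ZZ^2:|x|\leq n\}$, we set
\[
G(x):=\lim_{n\to\infty}\av{u_0\cdot u_x}^{\mathrm f}_{\La_n}\,,\qquad m_n:=\av{\cos\varphi_0}^0_{\La_n}\,,\qquad m:=\lim_{n\to\infty}m_n\,.
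\]
The susceptibility is $\chi:=\sum_xG(x)$. The interface tension $\tau\geq0$ is the free energy per unit length of a wall across which the phase jumps by $\theta_N$, see~\eqref{eq:tau}. We are interested in the two thresholds
\[
\beta_-(N):=\sup\{\beta: G\text{ decays exponentially}\}\,,\qquad \beta_+(N):=\inf\{\beta: m>0\}\,.
\]
The Berezinskii--Kosterlitz--Thouless point of the $XY$ model is $\bkt:=\beta_-(\infty)$.

A heuristic comparison of energy and entropy indicates the relevant scalings. A vortex in a region of size $\ell$ costs about $\pi\beta\log\ell$ and has about $\ell^2$ positions. Vortices should therefore bind when $\beta$ is of order one. A wall of length $\ell$ between the phases $0$ and $\theta_N$, which is the building block of the $BV$-type energy in~\cite{COR}, costs
\[
\beta(1-\cos\theta_N)\,\ell\approx\tfrac12\beta\theta_N^2\,\ell\,.
\]
The number of such walls grows exponentially in $\ell$, at a rate independent of $N$. The discreteness of the spins should therefore be felt only when $\beta\theta_N^2$ is of order one. In both regimes it is easy to let $N\to+\infty$ in a fixed box. The difficulty is to exchange this limit with the infinite-volume limit, arbitrarily close to a phase transition. The first result does so for vortex binding.

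\begin{theorem}[Regime $\beta\sim1$]\label{thm:one}
The following results hold:
\begin{itemize}
\item[i)] (Slow decay) If $\beta\geq\bkt$, then $\chi=+\infty$ for every $N$.
\item[ii)] (Exponential decay) Let $\beta_0<\bkt$. Then there exist $N_0$ and $C,c>0$ such that $m_n\leq Ce^{-cn}$ for all $N\geq N_0$, $\beta\leq\beta_0$, and $n\geq0$. Consequently, $\av{u_0\cdot u_x}$ decays exponentially in every Gibbs state.
\end{itemize}
In particular, $\beta_-(N)\leq\bkt$ and $\displaystyle\lim_{N\to\infty}\beta_-(N)=\bkt$.
\end{theorem}

Part i) is a known consequence of Ginibre's inequality, so the content of the theorem lies in part ii).

The second regime is governed by a different system. The discrete Gaussian model with coupling $J>0$ is the measure on height functions $h\colon\ZZ^2\to\ZZ$, vanishing outside $\La$, with weight $\exp(-\frac J2\sum_{xy}(h_x-h_y)^2)$. It has a roughening point $\JR\in(0,+\infty)$: as $\La\nearrow\ZZ^2$, the height $h_0$ stays tight if $J>\JR$ and delocalizes if $J<\JR$.

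\begin{theorem}[Regime $\beta\sim N^2$]\label{thm:two}
The following results hold:
\begin{itemize}
\item[i)] (Absence of order) Let $J<\JR$. Then there exists $N_0$ such that $m=0$ and $\tau=0$ whenever $N\geq N_0$ and $\beta\theta_N^2\leq J$.
\item[ii)] (Order) Let $J>\JR$. Then there exist $N_0$ and $c>0$ such that $m>0$ and $\tau\geq c$ whenever $N\geq N_0$ and $\beta\theta_N^2\geq J$.
\end{itemize}
In particular, $\displaystyle\lim_{N\to\infty}\frac{\beta_+(N)}{N^2}=\frac{\JR}{4\pi^2}$.
\end{theorem}

Thus, for large $N$, correlations tend to zero without being summable on the whole interval $\bkt\leq\beta\leq(\JR-o(1))\theta_N^{-2}$, and neither constant can be improved. This behavior of the two thresholds is the one observed numerically, see for instance~\cite{SMKO}. To our knowledge, neither limit was known to exist.

These theorems do not describe what happens near $\beta_\pm(N)$ for a fixed $N$. For example, they allow a transition like that of the Potts model with many states, at which the susceptibility stays bounded and the interface tension jumps. The next theorem excludes this for even $N$, with no largeness assumption.

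\begin{theorem}[Even $N$]\label{thm:even}
Let $N\geq4$ be even. Then $0<\beta_-\leq\beta_+<+\infty$ and the following results hold:
\begin{itemize}
\item[i)] (Disordered phase) If $\beta<\beta_-$, then $m_n$ decays exponentially, and so does $\av{u_0\cdot u_x}$ in every Gibbs state. Moreover, $\chi\to+\infty$ as $\beta\nearrow\beta_-$.
\item[ii)] (Massless phase) If $\beta_-\leq\beta\leq\beta_+$, then $\tau=0$ and
\[
\sum_{|x|=n}G(x)\geq\frac{1}{16\pi\beta^2(2n+1)}\qquad\text{for every }n\geq1\,.
\]
\item[iii)] (Ordered phase) If $\beta>\beta_+$, then $\tau>0$ and there exist $C,c>0$ such that the state $\av{\cdot}^0:=\lim_n\av{\cdot}^0_{\La_n}$ satisfies
\[
0\leq\av{u_0\cdot u_x}^0-m^2\leq Ce^{-c|x|}\qquad\text{for every }x\in\ZZ^2.
\]
Moreover, $\tau\to0$ as $\beta\searrow\beta_+$.
\end{itemize}
\end{theorem}

The results are collected in Table~\ref{table}, which is a positive-temperature counterpart of~\cite[Table~1]{COR}. Three questions remain open. We do not prove that $\beta_-<\beta_+$ for small values such as $N=5,6$, since our $N_0$ is not explicit. We do not prove that $m=0$ at the single point $\beta_+$. Finally, we do not know whether Theorem~\ref{thm:even} holds for odd $N\geq5$.

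\begin{table}[ht]
\renewcommand{\arraystretch}{1.6}
\begin{tabular}{|c|c|c|c|c|}
\hline
Regime & $\chi$ & $m$ & $\tau$ & Behavior\\
\hline\hline
$\beta\leq\bkt-\delta$ & finite & $0$ & $0$ & disordered\\
\hline
$\bkt\leq\beta\leq(\JR-\delta)\theta_N^{-2}$ & $+\infty$ & $0$ & $0$ & massless\\
\hline
$\beta\geq(\JR+\delta)\theta_N^{-2}$ & $+\infty$ & $>0$ & $>0$ & ordered, with interfaces\\
\hline
\end{tabular}
\medskip
\caption{The phases of the $N$-clock model for small $\delta>0$ and $N\geq N_0(\delta)$. For even $N$, Theorem~\ref{thm:even} also describes the two remaining windows.}
\label{table}
\end{table}

The limiting models have been studied intensively. New proofs of the transition in the $XY$ and Villain models were given in~\cite{vEL,AHPS}. Lammers proved sharpness for the dual height functions~\cite{Lam1} and matched their transition with that of the spins~\cite{Lam2}. This last result identifies the constant in Theorem~\ref{thm:two}-ii). The recent preprints~\cite{OA1,OA2,PW} give finer information on these models. They do not address finite $N$, and we do not use them.

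The proofs rest on three inequalities that may be useful elsewhere. Proposition~\ref{prop:criterion} is a finite-size criterion in the spirit of Simon~\cite{Sim}. It holds for every $N$, with a constant uniform in $N$, and applies both to the model and to its dual. Proposition~\ref{prop:comparison} dominates the clock model by a discrete Gaussian model with an arbitrarily small loss in the coupling. Proposition~\ref{prop:lieb} is an inequality of Lieb type for even $N$. Inequalities of this type are known for Ising spins and rotators~\cite{Lieb,Riv,AS}; see~\cite{CS,vEHL,GdM} for related results on other models. We obtain ours from the negative correlation between spin components found in~\cite{Mon,Dun,KPV}, used with two different pairs of axes. The other tools are Ginibre's doubling of variables~\cite{Gin,MMP}, the reflection clusters of Wolff and Chayes~\cite{Wol,Cha}, and the Ising surface tension arguments of~\cite{BLP,Leb,LP}.

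\section{Notation and preliminaries}

Given an even function $w\colon\S_N\to(0,+\infty)$, the model with weight $w$ is obtained by replacing~\eqref{eq:gibbs} with $\prod_{xy}w(\varphi_x-\varphi_y)$. The clock model has weight $w_\beta:=e^{\beta\cos}$. For free boundary conditions the product runs over the edges with both endpoints in $\La$. For a boundary condition $\eta$ it runs over the set $\mathcal E(\La)$ of edges with at least one endpoint in $\La$; in this case $\varphi=\eta$ on the outer vertex boundary $\de\La$, and the expectation is $\av{\cdot}^\eta_\La$. We set $m_\La(x):=\av{\cos\varphi_x}^0_\La$ and $\av{f;g}:=\av{fg}-\av f\av g$.

A kernel $K$ is called \emph{positive} if all the matrices $(K(\alpha_i,\alpha_j))_{i,j}$ are positive semidefinite. Sums, products, and exponentials of positive kernels are positive.

\subsection{Ginibre's inequality}\label{sec:ginibre}
We recall the construction of~\cite{Gin,MMP}, since we need it in addition to its usual consequences. Let $H\subset H'$ be closed subgroups of $\S_\infty$ and let $V$ be a finite set. For $j$ in a finite index set, fix $k_j\in\ZZ^V$, $0\leq\beta_j'\leq\beta_j$, and $\psi_j\in\RR$. Let $\av{\cdot}$ and $\av{\cdot}'$ be the probability measures on $H^V$ and $(H')^V$ with densities proportional to
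\[
\exp\sum_j\beta_j\cos(k_j\cdot\varphi)\qquad\text{and}\qquad\exp\sum_j\beta_j'\cos(k_j\cdot\varphi'-\psi_j)\,.
\]
We write $\varphi=\alpha-\gamma$ and $\varphi'=\alpha+\gamma$, where each pair $(\alpha_x,\gamma_x)$ carries the Haar measure of the group $\{(\alpha,\gamma)\in\S_\infty^2:\alpha-\gamma\in H,\ \alpha+\gamma\in H'\}$. This induces the Haar measure on $H\times H'$. Given the cosets $c_x:=\alpha_x+H$, the variables $\alpha$ and $\gamma$ are independent and identically distributed. With $A_j:=k_j\cdot\alpha-\psi_j/2$ and $B_j:=k_j\cdot\gamma-\psi_j/2$, the product of the two densities is the positive kernel
\[
W(\alpha,\gamma)=\prod_j\exp\big((\beta_j+\beta_j')\cos A_j\cos B_j+(\beta_j-\beta_j')\sin A_j\sin B_j\big)\,.
\]
Let $\dav{\cdot}$ be the expectation with density proportional to $W$. Under it, $\varphi$ and $\varphi'$ are independent with the two given laws. Conditioning on the cosets we get
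\begin{equation}\label{eq:positivity}
\dav{f(c)K(\alpha,\gamma)}\geq0\qquad\text{if }f\geq0\text{ and }KW\text{ is a positive kernel.}
\end{equation}

\begin{lemma}\label{lemma:ginibre}
For every $k\in\ZZ^V$ and every integer $l\geq1$,
\[
|\av{e^{\iota k\cdot\varphi'}}'|\leq\av{\cos(k\cdot\varphi)}\qquad\text{and}\qquad\av{\cos(lk\cdot\varphi)}\geq\av{\cos(k\cdot\varphi)}^{l^2}.
\]
\end{lemma}
\begin{proof}
For every $\psi\in\RR$ we have
\begin{equation}\label{eq:sinsin}
\cos(k\cdot\varphi)-\cos(k\cdot\varphi'-\psi)=2\sin(k\cdot\alpha-\tfrac\psi2)\sin(k\cdot\gamma-\tfrac\psi2)\,,
\end{equation}
and the first inequality follows from~\eqref{eq:positivity}.

The second is the analogue of an inequality in~\cite{RSD}. Take two identical measures and set $F_l:=\av{\cos(lk\cdot\varphi)}$ and $e_l(\alpha):=e^{\iota lk\cdot\alpha}$. The Hermitian form $(f,g):=\dav{f(\alpha)\overline{g(\gamma)}}$ is nonnegative, $(e_l,e_l)=F_l$, and $(e_{l+1},e_{l-1})=F_lF_1$. By the Cauchy--Schwarz inequality, $F_{l+1}F_{l-1}\geq F_l^2F_1^2$. If $F_1>0$, induction gives $F_{l+1}/F_l\geq F_1^{2l+1}$ and thus the claim. If $F_1=0$, the claim follows from the first inequality.
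\end{proof}

Boundary conditions enter as phases $\psi_j$. Hence, for the weight $w_\beta$,
\begin{equation}\label{eq:bc}
|\av{e^{\iota k\cdot\varphi}}^\eta_\La|\leq\av{\cos(k\cdot\varphi)}^0_\La\qquad\text{for every }\eta\text{ and every }k\in\ZZ^\La.
\end{equation}
It follows that the right-hand side is nonincreasing in $\La$. By Lemma~\ref{lemma:ginibre}, free correlations are nondecreasing in $\La$, and both are nondecreasing in $\beta$. In particular, the limits in the introduction exist and are invariant under the symmetries of the lattice. Conditioning on the spins outside $\La_{|x|-1}$, we obtain from~\eqref{eq:bc} that
\begin{equation}\label{eq:Gm}
|\av{u_0\cdot u_x}|\leq m_{|x|-1}\qquad\text{for }x\neq0
\end{equation}
in every Gibbs state, including the free one.

We shall need two properties of $\av{\cdot}^0$ for finite $N$. First, a local function $F$ is a finite combination of characters. By monotonicity, $\av F^0_\La$ is therefore close to $\av F^0$ uniformly over all $\La$ containing a large box around the support of $F$. Second, $\av{\cdot}^0$ is trivial on the tail $\sigma$-algebra. Indeed, by~\eqref{eq:bc} the conditional expectation of a character given the tail is bounded in modulus by its mean, so it is constant.

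\subsection{Results for the limiting models}
The Villain model is the model on $\S_\infty$ with the strictly positive weight $v_\beta(\alpha):=\sum_{k\in\ZZ}e^{-k^2/2\beta}\cos(k\alpha)$. We denote by $\bkt^{\mathrm V}$ its threshold for exponential decay, and by $\mathbf P^J_\La$, $\mathbf E^J_\La$ the law and the expectation of the discrete Gaussian model. We use the following known results.

\begin{theorem}\label{thm:known}
The numbers $\bkt$, $\bkt^{\mathrm V}$, and $\JR$ belong to $(0,+\infty)$. Moreover:
\begin{itemize}
\item[(a)] The $XY$ model has $\chi=+\infty$ for $\beta\geq\bkt$.
\item[(b)] The $XY$ and Villain models satisfy $m_n\leq\sum_{|x|=n}G(x)$ for $n\geq1$. In particular, $m_n$ decays exponentially for $\beta<\bkt$ and for $\beta<\bkt^{\mathrm V}$, respectively.
\item[(c)] The law of $h_0$ under $\mathbf P^J_{\La_n}$ is symmetric and log-concave. If $J<\JR$, then $\mathbf P^J_{\La_n}(h_0=0)\to0$ as $n\to+\infty$.
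\item[(d)] $\JR=1/\bkt^{\mathrm V}$.
\end{itemize}
\end{theorem}

For the first assertion and for (a) see~\cite{FS,vEL,AHPS}. Statement (b) is the Lieb--Rivasseau inequality~\cite{Lieb,Riv}, extended to the Villain model in~\cite{AHPS}, on the graph in which all vertices outside $\La_n$ are identified. For (c) see~\cite[Section~8.2]{She} and~\cite[Theorem~1.2 and Section~2]{AHPS}. Statement (d) is the result of~\cite{Lam2} for the Villain model.

\section{Duality and reflection clusters}

In this section $3\leq N<+\infty$ and $\beta>0$.

\subsection{The dual model}
The dual weight is the function on $\S_N$ given by
\begin{equation}\label{eq:dualweight}
w^*_\beta(\alpha):=\sum_{-N/2<k\leq N/2}e^{\beta(\cos(k\theta_N)-1)}\cos(k\alpha)\,.
\end{equation}
It is $N$ times the law at time $\beta$ of the continuous-time simple random walk on $\S_N$, so it is strictly positive. Quantities for the model with weight $w^*_\beta$ carry a star. We let $g_\kappa$ be the probability on $\S_N$ proportional to $e^{\kappa\cos}$.

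\begin{lemma}\label{lemma:weights}
Let $w\in\{w_\beta,w^*_\beta\}$. Then:
\begin{itemize}
\item[(i)] up to a constant factor, $w$ is a limit of convolution powers $g_\kappa^{*\ell}$;
\item[(ii)] $w(a-b)\geq w(a+b)$ for all $a,b\in\S_N\cap[0,\pi]$;
\item[(iii)] $w=g_\kappa*\mu$ for some $\kappa>0$ and $\mu\colon\S_N\to[0,+\infty)$. For $w_\beta$ one can take $\kappa=\beta$.
\end{itemize}
\end{lemma}
\begin{proof}
Only $w^*_\beta$ requires an argument. Choose $\kappa$ such that $e^{-\kappa(1-\cos\theta_N)}=\beta/2\ell$. As $\ell\to+\infty$, the probability $g_\kappa$ gives mass $\beta/2\ell+o(1/\ell)$ to each of $\pm\theta_N$ and mass $o(1/\ell)$ to the other nonzero points. Its $k$-th Fourier coefficient is $1-\frac\beta\ell(1-\cos(k\theta_N))+o(1/\ell)$. Hence $g_\kappa^{*\ell}\to w^*_\beta/N$, which is (i).

For even $w$ set $D_w(a,b):=w(a-b)-w(a+b)$. Since this function is odd in each variable,
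\[
D_{w_1*w_2}(a,b)=\sum_{c\in\S_N\cap(0,\pi)}D_{w_1}(a,c)D_{w_2}(c,b)\,.
\]
Thus (ii) is preserved by convolution, and it follows from (i).

Finally, convolution with $g_\kappa$ tends to the identity on $\RR^{\S_N}$ as $\kappa\to+\infty$. For large $\kappa$ it is invertible, and the solution of $g_\kappa*\mu=w^*_\beta$ is close to $w^*_\beta>0$. This proves (iii).
\end{proof}

By (i), the dual model is a limit of clock models on graphs whose edges are subdivided into chains. The same device is used for the Villain model in~\cite{AHPS}. In particular, \eqref{eq:bc}, \eqref{eq:Gm}, and the monotonicity in $\La$ hold for the dual model as well.

Let $\La$ be a rectangle and let $\La^*$ be the set of centers of the unit squares with a corner in $\La$. The edges inside $\La^*$ are exactly the duals of those in $\mathcal E(\La)$. Given a simple path $\Gamma$ in $\La^*$ from $a$ to $b$, set $\psi_{xy}=-\psi_{yx}:=\theta_N$ if $\Gamma$ crosses $xy$ with $x$ on its left, and $\psi_{xy}:=0$ on the remaining edges. We define
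\[
Z^\Gamma_\La:=\sum_\varphi\prod_{xy\in\mathcal E(\La)}e^{\beta\cos(\varphi_x-\varphi_y-\psi_{xy})}\,,
\]
where $\varphi=0$ outside $\La$, and we let $Z_\La$ be the same sum with $\psi=0$. The Kramers--Wannier identity reads
\begin{equation}\label{eq:duality}
Z^\Gamma_\La/Z_\La=\av{u_a\cdot u_b}^{*,\mathrm f}_{\La^*}\,.
\end{equation}
To see this, expand each factor $w^*_\beta$ in characters and sum over the dual spins. The surviving terms are the $\ZZ/N\ZZ$-valued flows on $\La^*$ with a unit source and a unit sink at the endpoints of $\Gamma$. Up to a rotation by a right angle, these are exactly the fields $(\varphi_x-\varphi_y-\psi_{xy})/\theta_N$. The denominator is treated in the same way.

The ratio in~\eqref{eq:duality} increases to $G^*(b-a)$ as $\La\nearrow\ZZ^2$. We define the interface tension by
\begin{equation}\label{eq:tau}
\tau:=\inf_{x\neq0}\frac{-\log G^*(x)}{|x|}=\inf_{\La,\Gamma}\frac{1}{|a-b|}\log\frac{Z_\La}{Z^\Gamma_\La}\,.
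\end{equation}
As an infimum of continuous functions, $\tau$ is upper semicontinuous in $\beta$. It is also nondecreasing, because every term of
\begin{equation}\label{eq:derivative}
\frac{\mathrm d}{\mathrm d\beta}\log\frac{Z_\La}{Z^\Gamma_\La}=\sum_{xy\in\mathcal E(\La)}\Big(\av{\cos(\varphi_x-\varphi_y)}^0_\La-\av{\cos(\varphi_x-\varphi_y-\psi_{xy})}^\Gamma_\La\Big)
\end{equation}
is nonnegative by Lemma~\ref{lemma:ginibre}. Here $\av{\cdot}^\Gamma_\La$ is the expectation associated with $Z^\Gamma_\La$.

\subsection{Reflection clusters}
We follow~\cite{Wol,Cha}; see also~\cite{DF}. Fix $\rho\in\{0,\theta_N/2\}$, with $\rho=0$ if the weight is $w^*_\beta$. The reflection $R\varphi:=-\varphi-2\rho$ preserves $\S_N$ and changes the sign of $t:=\sin(\varphi+\rho)$. Given the spins, we open the edges independently. An edge $xy$ with $t_xt_y>0$ is open with probability
\begin{equation}\label{eq:open}
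1-\frac{w(\varphi_x-R\varphi_y)}{w(\varphi_x-\varphi_y)}\,,
\end{equation}
and all other edges are closed. For $w_\beta$ this probability equals $1-e^{-2\beta t_xt_y}$, and for $w^*_\beta$ it is nonnegative by Lemma~\ref{lemma:weights}-(ii). We denote the joint law by $\PP$, its expectation by $\EE$, and connection by open edges by $\lr$.

A closed edge has weight $\min\{w(\varphi_x-\varphi_y),w(\varphi_x-R\varphi_y)\}$, which does not change if one endpoint is reflected. Hence the weight of a configuration is unchanged when we reflect all the spins in a union of open clusters. For a constant boundary condition $\eta$ with $\sin(\eta+\rho)>0$ this gives
\begin{equation}\label{eq:connection}
\sin(\eta+\rho)\,m_\La(y)=\av{t_y}^\eta_\La=\EE\big[|t_y|\,\mathbf 1_{\{y\lr\de\La\}}\big]\,.
\end{equation}

Now take the weight $w_\beta$, $\rho=\theta_N/2$, $\La=\La_n$, and $\eta=0$, and call the joint law $\PP_n$. Split $\de\La_n$ into the part $\de^+$ above the line $\{x_2=\frac12\}$ and the part $\de^-$ below it. Let $\Gamma_n$ run along this line from $(-n-\frac12,\frac12)$ to $(n+\frac12,\frac12)$. After shifting the phases above the line by $-\theta_N$, we see that $Z^{\Gamma_n}_{\La_n}$ is the partition function with boundary values $R0$ on $\de^+$ and $0$ on $\de^-$. With these values no open path joins $\de^+$ to $\de^-$. Reflecting the clusters that meet $\de^+$, we obtain
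\begin{equation}\label{eq:dobrushin}
\PP_n(\de^+\not\lr\de^-)=Z^{\Gamma_n}_{\La_n}/Z_{\La_n}\leq e^{-\tau(2n+1)}.
\end{equation}
This yields an analogue of an Ising inequality from~\cite{BLP}.

\begin{proposition}\label{prop:taum}
For every $N\geq3$ we have $\tau\leq2\beta m$.
\end{proposition}
\begin{proof}
The positive values of $t$ are at least $\sin\rho$. By~\eqref{eq:connection}, $\PP_n(y\lr\de\La_n)\leq m_{\La_n}(y)$. Let $X$ be the number of vertices $(i,0)$, $|i|\leq n$, that are connected to $\de\La_n$ without using the edges crossed by $\Gamma_n$. Then $\EE X\leq\sum_{|i|\leq n}m_{n-|i|}$.

Condition on the spins and on the edges not crossed by $\Gamma_n$. With probability at least $e^{-2\beta X}$, the edges going up from these $X$ vertices are all closed, and then $\de^+\not\lr\de^-$. By~\eqref{eq:dobrushin} and Jensen's inequality,
\[
\tau(2n+1)\leq-\log\EE\big[e^{-2\beta X}\big]\leq2\beta\sum_{|i|\leq n}m_{n-|i|}\,.
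\]
We divide by $2n+1$ and let $n\to+\infty$.
\end{proof}

\section{A finite-size criterion}

The result of this section is used in all three theorems. Its constant depends on the weight only through the Lipschitz constant $L$ of $\log w$ with respect to the geodesic distance on $\S_N$. Note that $L\leq\beta$ for $w=w_\beta$.

\begin{proposition}[Finite-size criterion]\label{prop:criterion}
Let $3\leq N<+\infty$ and $w\in\{w_\beta,w^*_\beta\}$. For $n\geq0$ set
\[
\lambda_n:=16\pi L\,(2n+1)\,m_n\,.
\]
Then $m_r\leq\lambda_n\,m_{r-n-2}$ for every $r\geq n+2$. In particular,
\begin{equation}\label{eq:decay}
m_r\leq\lambda_n^{\lfloor r/(n+2)\rfloor}\qquad\text{for every }r\geq0\,.
\end{equation}
\end{proposition}
\begin{proof}
We work in $\La_r$ with boundary condition $\eta=\theta_N$ and with $\rho=0$. Let $f$ be the conditional expectation of $t_0=\sin\varphi_0$ given the spins outside $\La_n$. It depends only on the spins on $\de\La_n$, and it changes sign when all of them are reflected. By~\eqref{eq:bc}, $|f|\leq m_n$.

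On the event $\{\de\La_n\not\lr\de\La_r\}$ we reflect all the clusters that do not meet $\de\La_r$. This preserves $\PP$ and changes the sign of $f$, so the event does not contribute to $\EE f$. Therefore
\begin{equation}\label{eq:crit1}
\sin(\theta_N)\,m_r=\EE f\leq m_n\sum_{z\in\de\La_n}\PP(z\lr\de\La_r)\,.
\end{equation}

If $z\lr\de\La_r$, then some edge $zy$ is open and $y$ is connected to $\de\La_r$ without using it. Given the spins, these two events are independent. The distance between $\varphi_z-\varphi_y$ and $\varphi_z+\varphi_y$ is at most $\pi|\sin\varphi_y|$. By~\eqref{eq:open} and the inequality $1-s\leq-\log s$, the edge $zy$ is open with conditional probability at most $\pi L|t_y|$. Hence~\eqref{eq:connection} gives
\[
\PP(z\lr\de\La_r)\leq\pi L\sum_{y\sim z}\EE\big[|t_y|\mathbf 1_{\{y\lr\de\La_r\}}\big]=\pi L\sin(\theta_N)\sum_{y\sim z}m_{\La_r}(y)\leq4\pi L\sin(\theta_N)\,m_{r-n-2}\,.
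\]
In the last step we used that $y+\La_{r-n-2}\subset\La_r$. We insert this in~\eqref{eq:crit1}. The factor $\sin(\theta_N)$ cancels, and $\de\La_n$ has $4(2n+1)$ points, so the claim follows.
\end{proof}

\section{Proofs in the regime \texorpdfstring{$\beta\sim1$}{beta of order 1}}

\begin{proof}[Proof of Theorem~\ref{thm:one}]
By Lemma~\ref{lemma:ginibre} with $H=\S_N$ and $H'=\S_\infty$, the function $G$ of the clock model dominates that of the $XY$ model. Thus i) follows from Theorem~\ref{thm:known}-(a).

To prove ii), by monotonicity we may assume that $\beta=\beta_0$. By Theorem~\ref{thm:known}-(b) we can fix $n$ such that $16\pi\beta_0(2n+1)m_n\leq\frac14$ for the $XY$ model. In the fixed box $\La_n$, the sums defining $m_n$ for the clock model are Riemann sums for the corresponding $XY$ integrals. Hence $\lambda_n\leq\frac12$ for all large $N$. We conclude by~\eqref{eq:decay} and~\eqref{eq:Gm}.
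\end{proof}

\section{Proofs in the regime \texorpdfstring{$\beta\sim N^2$}{beta of order N squared}}

For Theorem~\ref{thm:two}-i) we compare the clock model with the discrete Gaussian model. For the Villain form of the interaction such a comparison follows from known correlation inequalities, cf.~\cite{EPS,RSD}. The cosine weight cannot be handled by increasing couplings as in Lemma~\ref{lemma:ginibre}. Instead, we show directly that the kernel arising from the doubling of variables is positive. The reason is that, after normalization, it is a slowly varying Toeplitz matrix with positive symbol.

\begin{lemma}\label{lemma:kernel}
Let $0<J<J'$. There exists $N_0$ such that, if $N\geq N_0$ and $0\leq\beta\theta_N^2\leq J$, then
\[
K(a,b):=\exp\Big(\beta\cos\big(\theta_N(a+b)\big)-\frac{J'}2(a-b)^2\Big)
\]
is a positive kernel on $\ZZ$ and on $\ZZ+\frac12$.
\end{lemma}
\begin{proof}
Write $\theta=\theta_N$ and $\delta:=J'-J$. It suffices to consider the normalized kernel
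\[
M(a,b):=\frac{K(a,b)}{\sqrt{K(a,a)K(b,b)}}=\exp\Big(\beta\cos\big(\theta(a+b)\big)\big(1-\cos(\theta(a-b))\big)-\frac{J'}2(a-b)^2\Big)\,.
\]
It satisfies $0<M(a,b)\leq e^{-\delta(a-b)^2/2}$. By Poisson summation there exists $c_0>0$ such that
\begin{equation}\label{eq:symbol}
\sum_{k\in\ZZ}e^{-\tilde Jk^2/2}e^{\iota k\xi}=\sqrt{2\pi/\tilde J}\,\sum_{j\in\ZZ}e^{-(\xi+2\pi j)^2/2\tilde J}\geq c_0
\end{equation}
for all $\xi\in\RR$ and $\tilde J\in[\delta,J+J']$. Fix an integer $\ell$ so large that
\begin{equation}\label{eq:ell}
\frac1\ell\sum_{k\in\ZZ}|k|\,e^{-\delta k^2/2}\leq\frac{c_0}2\,.
\end{equation}

Let $I$ be a block of $\ell$ consecutive points, let $a_0\in I$, and set $\tilde J:=J'-\beta\theta^2\cos(2\theta a_0)\in[\delta,J+J']$. For $a,b\in I$, Taylor's formula gives
\[
\Big|\log M(a,b)+\frac{\tilde J}2(a-b)^2\Big|\leq J\big(\theta\ell^3+\theta^2\ell^4\big)\,.
\]
By~\eqref{eq:symbol}, the matrix $(e^{-\tilde J(a-b)^2/2})_{a,b\in I}$ is bounded from below by $c_0\,\mathrm{Id}$. Hence, for $N$ large, independently of $I$ and $\beta$, the restriction of $M$ to $I\times I$ is bounded from below by $\frac{c_0}2\mathrm{Id}$.

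We sum these restrictions over all blocks and divide by $\ell$. This shows that the kernel
\[
M_\ell(a,b):=M(a,b)\,\big(1-|a-b|/\ell\big)_+
\]
is bounded from below by $\frac{c_0}2\mathrm{Id}$. By~\eqref{eq:ell} and Schur's test, $M-M_\ell$ has operator norm at most $\frac{c_0}2$. Thus $M$ is positive.
\end{proof}

\begin{proposition}[Comparison with the discrete Gaussian model]\label{prop:comparison}
Let $J$, $J'$, $N$, and $\beta$ be as in Lemma~\ref{lemma:kernel}. Then, for every finite $\La\subset\ZZ^2$ and every $k\in\ZZ^\La$,
\[
\av{\cos(k\cdot\varphi)}^0_\La\leq\mathbf E^{J'}_\La\big[\cos(\theta_N\,k\cdot h)\big]\,.
\]
\end{proposition}
\begin{proof}
Fix $s>0$. Let $j,h\in\ZZ^\La$, extended by zero, be independent with weights
\[
e^{-s\sum_xj_x^2}\prod_{xy\in\mathcal E(\La)}e^{\beta\cos(\theta_N(j_x-j_y))}\qquad\text{and}\qquad e^{-s\sum_xh_x^2}\prod_{xy\in\mathcal E(\La)}e^{-\frac{J'}2(h_x-h_y)^2}.
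\]
Write $j=a+b$ and $h=a-b$. Then $a$ and $b$ range over a common coset $c+\ZZ^\La$, with $c\in\{0,\frac12\}^\La$. Up to a positive factor, the expectation of $\cos(\theta_Nk\cdot h)-\cos(\theta_Nk\cdot j)$ equals
\[
\sum_c\ \sum_{a,b\in c+\ZZ^\La}F(a)F(b)\prod_{xy\in\mathcal E(\La)}K(a_x-a_y,\,b_x-b_y)\,,
\]
where $F(a):=\sin(\theta_Nk\cdot a)\,e^{-2s\sum_xa_x^2}$. For fixed $c$ the product is a bounded positive kernel by Lemma~\ref{lemma:kernel}. Hence the sum is nonnegative.

As $s\to0$, the law of $h$ converges to $\mathbf P^{J'}_\La$. The law of $\theta_Nj$ modulo $2\pi$ converges to $\av{\cdot}^0_\La$, because the sums of $e^{-sl^2}$ over the residue classes of $l$ modulo $N$ are asymptotically equal. This proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}-i)]
Choose $J'\in(J,\JR)$, let $N\geq N_0$ be as in Lemma~\ref{lemma:kernel}, and set $P_n(l):=\mathbf P^{J'}_{\La_n}(h_0=l)$. By Theorem~\ref{thm:known}-(c), $P_n$ is unimodal with maximum $P_n(0)\to0$. Proposition~\ref{prop:comparison} and summation by parts give
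\[
|1-e^{\iota\theta_N}|\,m_n\leq\Big|\sum_l\big(P_n(l)-P_n(l-1)\big)e^{\iota\theta_Nl}\Big|\leq2P_n(0)\to0\,.
\]
Hence $m=0$, and $\tau=0$ by Proposition~\ref{prop:taum}.
\end{proof}

For the opposite bound we apply the finite-size criterion to the dual model.

\begin{proof}[Proof of Theorem~\ref{thm:two}-ii)]
Since $\tau$ and $m$ are nondecreasing in $\beta$, we may assume that $\beta=J\theta_N^{-2}$. The coefficients in~\eqref{eq:dualweight} are bounded by $e^{-2Jk^2/\pi^2}$ and converge to $e^{-Jk^2/2}$ as $N\to+\infty$. Therefore the trigonometric polynomial~\eqref{eq:dualweight} converges in $C^1(\S_\infty)$ to the Villain weight $v_{1/J}>0$. It follows that the Lipschitz constant $L$ of $\log w^*_\beta$ stays bounded. It also follows that, for each fixed $n$, $m^*_n$ converges to the corresponding quantity for the Villain model.

By Theorem~\ref{thm:known}-(d) we have $1/J<\bkt^{\mathrm V}$. By Theorem~\ref{thm:known}-(b), we can thus fix $n$ such that the dual model has $\lambda_n\leq\frac12$ for all large $N$. Moreover, $m^*_0$ stays bounded away from $1$. From~\eqref{eq:Gm} and~\eqref{eq:decay} we get
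\[
G^*(x)\leq m^*_{|x|-1}\leq\min\big\{m_0^*,\,2^{-\lfloor(|x|-1)/(n+2)\rfloor}\big\}\leq e^{-c|x|}\qquad\text{for }x\neq0\,,
\]
with $c>0$ independent of $N$. Hence $\tau\geq c$, and $m>0$ by Proposition~\ref{prop:taum}.
\end{proof}

\section{Proofs for even \texorpdfstring{$N$}{N}}

From now on $N\geq4$ is even. We set $p_x:=\cos\varphi_x$ and $q_x:=\sin\varphi_x$.

\subsection{An inequality of Lieb type}
Consider any finite graph, with couplings $\beta_{xy}\geq0$ and fields $\hh_x\geq0$. Let $\av{\cdot}_\hh$ be the expectation for $\S_N$-valued phases with weight
\[
\exp\Big(\sum_{xy}\beta_{xy}\cos(\varphi_x-\varphi_y)+\sum_x\hh_x\cos\varphi_x\Big)\,.
\]
For $\rho\in\{0,\theta_N/2\}$ we write
\[
s_x:=\cos(\varphi_x+\rho)=\xi_x\cos\vartheta_x\,,\qquad t_x:=\sin(\varphi_x+\rho)=\zeta_x\sin\vartheta_x\,,
\]
with $\vartheta_x\in[0,\frac\pi2]$ and $\xi_x,\zeta_x\in\{\pm1\}$. Since $N$ is even, $\S_N+\rho$ is symmetric with respect to both coordinate axes. Under the uniform measure we may therefore take $\vartheta_x$, $\xi_x$, and $\zeta_x$ independent, with uniform signs. For rotators the next lemma goes back to~\cite{Mon,Dun,KPV,Cha}; we include the proof, which only uses this symmetry.

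\begin{lemma}\label{lemma:fkg}
The field $\vartheta$ is positively associated under $\av{\cdot}_\hh$. Moreover, if $S$ is a product of variables $s_x$ and $T$ is a product of variables $t_y$, then $\av{S;T}_\hh\leq0$.
\end{lemma}
\begin{proof}
We have $\cos(\varphi_x-\varphi_y)=s_xs_y+t_xt_y$ and $\cos\varphi_x=s_x\cos\rho+t_x\sin\rho$. Given $\vartheta$, the signs $\xi$ and $\zeta$ are thus independent ferromagnetic Ising models with nonnegative fields. With respect to a product measure, $\vartheta$ has density proportional to $Y(\cos\vartheta;\hh\cos\rho)\,Y(\sin\vartheta;\hh\sin\rho)$, where
\[
Y(r;\hh):=\sum_\xi\exp\Big(\sum_{xy}\beta_{xy}r_xr_y\xi_x\xi_y+\sum_x\hh_xr_x\xi_x\Big)\,.
\]
For $r\geq0$ and $x\neq y$, the derivative $\de_{r_x}\de_{r_y}\log Y$ is a combination, with nonnegative coefficients, of Ising correlations and covariances of products of spins. It is nonnegative by Griffiths' inequalities. Since $\cos$ and $\sin$ are monotone on $[0,\frac\pi2]$, both factors of the density satisfy the FKG lattice condition in $\vartheta$. This gives the positive association.

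Given $\vartheta$, the variables $S$ and $T$ are independent. By Griffiths' inequalities, the conditional mean of $S$ is nonincreasing in $\vartheta$ and that of $T$ is nondecreasing. Hence $\av{S;T}_\hh\leq0$.
\end{proof}

\begin{proposition}[Lieb-type inequality]\label{prop:lieb}
For all vertices $x,y$ we have
\begin{equation}\label{eq:transverse}
\av{p_x;p_y}_\hh\leq\av{q_xq_y}_\hh\leq\tfrac12\av{u_x\cdot u_y}_{\hh=0}\,.
\end{equation}
Consequently,
\begin{equation}\label{eq:lieb}
\av{p_x}_\hh\leq\frac12\sum_y\hh_y\,\av{u_x\cdot u_y}_{\hh=0}\,.
\end{equation}
\end{proposition}
\begin{proof}
First take $\rho=\theta_N/2\in(0,\frac\pi4]$. Then $s=p\cos\rho-q\sin\rho$ and $t=p\sin\rho+q\cos\rho$. The measure is invariant under $q\mapsto-q$, so Lemma~\ref{lemma:fkg} gives
\[
0\geq\av{s_x;t_y}_\hh=\sin\rho\cos\rho\,\big(\av{p_x;p_y}_\hh-\av{q_xq_y}_\hh\big)\,.
\]
Next take $\rho=0$. The same lemma gives $\de_{\hh_z}\av{q_xq_y}_\hh=\av{p_z;q_xq_y}_\hh\leq0$ for every $z$. At $\hh=0$, invariance under rotation by $\theta_N$ yields $\av{\cos(\varphi_x+\varphi_y)}=0$, and so $\av{q_xq_y}=\frac12\av{u_x\cdot u_y}$. This proves~\eqref{eq:transverse}.

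Finally, $\frac{\mathrm d}{\mathrm dl}\av{p_x}_{l\hh}=\sum_y\hh_y\av{p_x;p_y}_{l\hh}$. Integrating over $l\in[0,1]$ we obtain~\eqref{eq:lieb}.
\end{proof}

\begin{remark}
Some restriction on $N$ is necessary. For $N=3$ and a single vertex, $\av{p}_\hh=\hh/2+\hh^2/8+O(\hh^3)$, which violates~\eqref{eq:lieb}.
\end{remark}

Together with the finite-size criterion, this gives a dichotomy for both the model and its dual.

\begin{proposition}\label{prop:dichotomy}
Let $w\in\{w_\beta,w^*_\beta\}$ and let $\kappa$ be as in Lemma~\ref{lemma:weights}-(iii). Then exactly one of the following holds:
\begin{itemize}
\item[(A)] $\lambda_n<1$ for some $n$, and $m_n$ and $G$ decay exponentially;
\item[(B)] $\sum_{|x|=n}G(x)\geq\big(16\pi L\kappa\,(2n+1)\big)^{-1}$ for every $n\geq1$, and $G$ is not summable.
\end{itemize}
For each of the two families of weights, the set of $\beta$ for which (A) holds is open.
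\end{proposition}
\begin{proof}
We insert $w=g_\kappa*\mu$ on every edge joining $\La_n$ to $\de\La_n$. This represents $\av{\cdot}^0_{\La_n}$ as a convex combination of measures in which each such edge is replaced by a field of strength $\kappa$ in some direction. By Lemma~\ref{lemma:ginibre}, the mean of $p_0$ is largest when all these fields have direction $0$. The resulting field is supported on $\{|x|=n\}$ and is at most $2\kappa$. Then~\eqref{eq:lieb} gives
\begin{equation}\label{eq:mG}
m_n\leq\kappa\sum_{|x|=n}\av{u_0\cdot u_x}^{\mathrm f}_{\La_n}\leq\kappa\sum_{|x|=n}G(x)\qquad\text{for }n\geq1\,.
\end{equation}
For $w=w^*_\beta$, both inequalities are first applied with the edges inside $\La_n$ replaced by chains, and we pass to the limit by Lemma~\ref{lemma:weights}-(i).

If $\lambda_n<1$ for some $n$, then (A) holds by~\eqref{eq:decay} and~\eqref{eq:Gm}. Otherwise (B) holds by~\eqref{eq:mG}. The openness follows from the continuity of $\lambda_n$ in $\beta$.
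\end{proof}

\subsection{The ordered phase}
We now prove a converse of Proposition~\ref{prop:taum}. For Ising spins it is due to Lebowitz and Pfister~\cite{LP} and relies on an inequality from~\cite{Leb}. We apply their argument to the parity of $\varphi_x/\theta_N$, after showing that the energy of a wall controls its effect on the parity.

\begin{proposition}\label{prop:LP}
If $m>0$ at $\beta_0$, then $\tau>0$ at every $\beta_1>\beta_0$.
\end{proposition}
\begin{proof}
Note that $\beta_0>0$. Fix a rectangle $\La$, a path $\Gamma$ in $\La^*$ from $a$ to $b$, and $\beta\in[\beta_0,\beta_1]$. We use the construction of Subsection~\ref{sec:ginibre} for the measures $\av{\cdot}:=\av{\cdot}^0_\La$ and $\av{\cdot}':=\av{\cdot}^\Gamma_\La$. For $e=xy\in\mathcal E(\La)$ set
\[
\Delta_e^{l}:=\av{\cos(l(\varphi_x-\varphi_y))}-\av{\cos(l(\varphi'_x-\varphi'_y-\psi_{xy}))}'=2\dav{\sin(lA_e)\sin(lB_e)}\,,
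\]
where the equality comes from~\eqref{eq:sinsin}. By~\eqref{eq:derivative} we have to bound $\sum_e\Delta^1_e$ from below.

\step{1}{From the energy to the parity}
We claim that $\Delta_e^{N/2}\leq C\Delta^1_e$, with $C$ depending only on $N$, $\beta_0$, and $\beta_1$. Write $\sin(\frac N2A)=U(\cos A)\sin A$ with a polynomial $U$. The factor of $W$ associated with $e$ is $e^{2\beta\cos A_e\cos B_e}$, and $\cos A_e$, $\cos B_e$ belong to the finite set $\mathcal C:=\cos(\frac\pi N\ZZ)$. The matrix
\[
\big(e^{2\beta rr'}\big)_{r,r'\in\mathcal C}=\sum_{j\geq0}\frac{(2\beta)^j}{j!}\big(r^jr'^j\big)_{r,r'\in\mathcal C}
\]
is strictly positive definite, since polynomials span all functions on $\mathcal C$. Hence $(C-U(r)U(r'))e^{2\beta rr'}$ is a positive kernel on $\mathcal C$ for $C$ large, uniformly in $\beta\in[\beta_0,\beta_1]$. By~\eqref{eq:positivity},
\[
C\Delta^1_e-\Delta^{N/2}_e=2\dav{\sin A_e\sin B_e\,\big(C-U(\cos A_e)U(\cos B_e)\big)}\geq0\,.
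\]

\step{2}{Lebowitz's inequality for the parity}
Set $\epsilon_x:=e^{\iota N\varphi_x/2}$ and $\epsilon'_x:=e^{\iota N\varphi'_x/2}$, both in $\{\pm1\}$. Let $\sigma_e:=-1$ if $\Gamma$ crosses $e$, and $\sigma_e:=1$ otherwise. Then
\[
\epsilon_x\epsilon_y-\sigma_e\epsilon'_x\epsilon'_y=2\sin(\tfrac N2A_e)\sin(\tfrac N2B_e)\,.
\]
Moreover, $\epsilon_y\epsilon'_y=e^{\iota N\alpha_y}$ depends only on the coset $c_y$. We multiply the previous identity by $1\pm\epsilon_y\epsilon'_y\geq0$ and apply~\eqref{eq:positivity}. This gives
\[
\Delta^{N/2}_e\geq\big|\av{\epsilon_x}\av{\epsilon'_y}'-\sigma_e\av{\epsilon'_x}'\av{\epsilon_y}\big|\,.
\]
By Lemma~\ref{lemma:ginibre}, $\av{\epsilon_x}\geq c_1:=m(\beta_0)^{N^2/4}>0$ for all $x$. With $r_x:=\av{\epsilon'_x}'/\av{\epsilon_x}$ we obtain
\begin{equation}\label{eq:lebowitz}
\Delta_e^{N/2}\geq c_1^2\,|r_y-\sigma_er_x|\,.
\end{equation}

\step{3}{Summation along columns}
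By symmetry we may assume that $|a-b|=|a_1-b_1|$. There are $|a-b|$ lattice columns strictly between $a$ and $b$, and $\Gamma$ crosses each of them an odd number of times. Along such a column, multiply $r_x$ by the product of the signs $\sigma_e$ of the edges below $x$. Since $r=1$ on $\de\La$, the resulting sequence goes from $1$ to $-1$. Hence the sum of $|r_y-\sigma_er_x|$ over the column is at least $2$. By~\eqref{eq:derivative}, Step~1, and~\eqref{eq:lebowitz},
\[
\frac{\mathrm d}{\mathrm d\beta}\log\frac{Z_\La}{Z^\Gamma_\La}\geq\frac{2c_1^2}{C}\,|a-b|\,.
\]
We integrate over $[\beta_0,\beta_1]$ and recall that $Z_\La\geq Z^\Gamma_\La$. It follows that $\tau\geq2c_1^2(\beta_1-\beta_0)/C$ at $\beta_1$.
\end{proof}

\begin{proposition}\label{prop:clustering}
If $\tau>0$, then $0\leq\av{u_0\cdot u_x}^0-m^2\leq Ce^{-c|x|}$ for some $C,c>0$.
\end{proposition}
\begin{proof}
We use the measures $\PP_n$ from~\eqref{eq:dobrushin}, for which $\rho=\theta_N/2$ and $t$ never vanishes. They converge locally to a measure $\PP$ that is invariant under the symmetries of the lattice. A \emph{dual path} will be a path in the dual lattice that crosses only closed edges.

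\step{1}{Dual paths are short}
Given $\vartheta$, the open edges under $\PP_n$ form the wired random-cluster model associated with the Ising spins $\zeta$. This model is positively associated and stochastically increasing in its couplings $\beta\sin\vartheta_x\sin\vartheta_y$, see~\cite[Chapter~3]{Gri}. By Lemma~\ref{lemma:fkg}, the open edges are therefore positively associated under $\PP_n$. We claim that
\begin{equation}\label{eq:dualpath}
\PP(a\text{ and }b\text{ are joined by a dual path})\leq e^{-\tau|a-b|}.
\end{equation}

We may assume that $a=(\frac12,\frac12)$ and $d:=b_1-a_1=|a-b|\geq1$. Let $\mathcal A$ be the event that such a path exists inside a fixed finite box, and let $0<P_0<\PP(\mathcal A)$. Let $\mathcal A'$ be the mirror image of $\mathcal A$ in the vertical line through $b$. On $\mathcal A\cap\mathcal A'$ a dual path joins $a$ to $a+(2d,0)$.

Consider the translates of $\mathcal A$ and $\mathcal A'$ by multiples of $(2d,0)$. By the uniform convergence noted in Subsection~\ref{sec:ginibre}, all those lying in $\La_n$ farther than a fixed distance from $\de\La_n$ have $\PP_n$-probability at least $P_0$. Intersecting at most $(2n+1)/d$ of them, we join two points of $\Gamma_n$ whose distances from its two endpoints are bounded independently of $n$. Closing a bounded number of further edges, we separate $\de^+$ from $\de^-$. All these events are decreasing, so~\eqref{eq:dobrushin} yields
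\[
e^{-\tau(2n+1)}\geq\PP_n(\de^+\not\lr\de^-)\geq c_2\,P_0^{(2n+1)/d},
\]
with $c_2>0$ independent of $n$. Thus $P_0\leq e^{-\tau d}$. Letting $P_0\nearrow\PP(\mathcal A)$ and then enlarging the box, we obtain~\eqref{eq:dualpath}.

\step{2}{Components of $\{t<0\}$ are small}
By~\eqref{eq:dualpath}, almost surely there is no infinite dual path. Edges between $\{t>0\}$ and $\{t<0\}$ are closed. By planarity, these two sets cannot both have an infinite connected component.

We claim that $\{t>0\}$ has one almost surely. Otherwise, by tail triviality, it almost surely has none, and $t<0$ on every infinite open cluster. Finite clusters do not contribute to $\av{t_0}^0$, since the invariance under their reflection passes to the local limit. Hence $m\sin\rho=\av{t_0}^0\leq0$. This contradicts Proposition~\ref{prop:taum}.

All components of $\{t<0\}$ are therefore finite. Let $\mathcal B_r$ be the event that a path in $\{t<0\}$ joins $0$ to $\{|y|=r\}$. On $\mathcal B_r$ the origin is surrounded by a dual circuit of some diameter $D\geq r$. This circuit lies in $[-D,D]^2$ and contains two points at distance $D$. By~\eqref{eq:dualpath},
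\[
\PP(\mathcal B_r)\leq C\sum_{D\geq r}D^3e^{-\tau D}\leq Ce^{-\tau r/2}.
\]

\step{3}{Conclusion}
Let $x\neq0$. We now use the clusters with $\rho=0$ for the measure $\av{\cdot}^0_{\La_n}$. No open edge meets $\de\La_n$, because $q=0$ there. By reflecting the cluster of the origin, we see that $\av{q_0q_x}^0_{\La_n}$ is nonnegative and at most twice the probability that $0\lr x$ and $q_0<0$.

On this event a path in $\{q<0\}$ joins $0$ to $x$. For $\varphi\in\S_N$, the inequality $\sin\varphi<0$ implies $\sin(\varphi+\theta_N/2)<0$. Hence the local event $\mathcal B_{|x|}$ occurs. Letting $n\to+\infty$ we get
\[
0\leq\av{q_0q_x}^0\leq2\,\PP(\mathcal B_{|x|})\,.
\]
Finally, $\av{u_0\cdot u_x}^0-m^2=\av{p_0;p_x}^0+\av{q_0q_x}^0$. The first term on the right is nonnegative by Lemma~\ref{lemma:ginibre}, and it is at most the second by~\eqref{eq:transverse}. This concludes the proof.
\end{proof}

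We can now put the pieces together.

\begin{proof}[Proof of Theorem~\ref{thm:even}]
Consider first the weight $w_\beta$. Alternative (A) of Proposition~\ref{prop:dichotomy} holds for small $\beta$, because $L\leq\beta$. It holds if and only if $G$ decays exponentially, and it is an open condition. Since $G$ is nondecreasing in $\beta$, (A) holds exactly for $\beta<\beta_-$. This proves the first part of i) and the inequalities $0<\beta_-\leq\beta_+$.

For $\beta\geq\beta_-$ alternative (B) holds with $\kappa=\beta$ and $L\leq\beta$. This is the lower bound in ii). In particular, $\chi=+\infty$ at $\beta_-$, which is finite by Theorem~\ref{thm:one}-i). As a supremum of continuous functions, $\chi$ is lower semicontinuous in $\beta$. Hence $\chi\to+\infty$ as $\beta\nearrow\beta_-$.

Consider next the weight $w^*_\beta$. By~\eqref{eq:tau}, \eqref{eq:Gm}, and $m_0^*<1$, alternative (A) holds if and only if $\tau>0$. Thus $\{\beta>0:\tau>0\}$ is open. It contains all large $\beta$, since $w^*_\beta\to1$ and $L\to0$ as $\beta\to+\infty$. By Proposition~\ref{prop:taum} it is contained in $[\beta_+,+\infty)$, so $\beta_+<+\infty$. By Proposition~\ref{prop:LP} it contains $(\beta_+,+\infty)$. Being open, it equals $(\beta_+,+\infty)$.

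In particular, $\tau=0$ for $\beta\leq\beta_+$, which completes ii). By upper semicontinuity, $\tau\to0$ as $\beta\searrow\beta_+$. The remaining assertion in iii) is Proposition~\ref{prop:clustering}.
\end{proof}

\end{document}
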